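\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lens}{\mathcal{L}}
\newcommand{\ttop}{\Theta^{3,\mathrm{top}}_{\Q}}
\newcommand{\saw}[1]{\bigl(\!\bigl(#1\bigr)\!\bigr)}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\begin{document}
\title{Topological rational cobordisms and integral homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aceto, Celoria and Park showed that the smooth rational homology cobordism class of a connected sum of lens spaces has a canonical representative whose first homology embeds in that of every other representative. We remove the smoothness hypothesis, and we determine exactly which linking forms occur in the class. It follows that Lisca's classification of sums of lens spaces holds in the topological category, that topologically slice $2$-bridge knots are smoothly slice, and that the linking form does not classify rational homology spheres up to topological rational homology cobordism. The proof combines a count of flat connections that is valid for topological $4$-manifolds with a solution of the Casson--Gordon conjecture on signatures of lens spaces.
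\end{abstract}
\maketitle

\section{Introduction}

Two rational homology $3$-spheres $Y_0,Y_1$ are \emph{$\Q$-homology cobordant} if $-Y_0\sqcup Y_1$ bounds a $4$-manifold with the rational homology of $S^3\times[0,1]$. The classes form a group under connected sum. We write $\Theta^3_\Q$ for this group when the cobordisms are smooth, and $\ttop$ when they are only topological. Let $\lens\subset\Theta^3_\Q$ be the subgroup generated by lens spaces.

Aceto, Celoria and Park \cite[Theorem 1.1]{ACP} proved that each class in $\lens$ contains a unique connected sum of lens spaces $L$ such that $H_1(L)$ embeds in $H_1(Y)$ for every $Y$ smoothly cobordant to $L$. Their proof rests on Donaldson's diagonalization theorem, which is false for topological manifolds. We show that the conclusion holds without smoothness, and we sharpen it to a necessary and sufficient condition.

\begin{theorem}\label{thm:main}
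Every class in $\lens$ contains a connected sum of lens spaces $L$ such that, for every $Y$ that is \emph{topologically} $\Q$-homology cobordant to $L$, there is an injection
$$H_1(L;\Z)\hookrightarrow H_1(Y;\Z).$$
No other connected sum of lens spaces in the topological class of $L$ has this property. Moreover, a linking form on a finite abelian group $G$ is that of some such $Y$ if and only if $G$ has an isotropic subgroup $B$ with $B^\perp/B$ isometric to the linking form of $L$.
\end{theorem}

The proof replaces Donaldson's theorem by two results about the Casson--Gordon signatures $\sigma(L,\chi)$ of a lens space $L$, where $\chi\colon H_1(L)\to U(1)$ is a character. Let $W$ have boundary $L_1\sqcup\dots\sqcup L_p$, and let $\chi=(\chi_1,\dots,\chi_p)$ be a nontrivial character of $\partial W$ that extends over $W$. Its \emph{support} is the set of $i$ with $\chi_i\ne1$. Let $\chi_S$ be the character equal to $\chi_i$ for $i\in S$ and trivial elsewhere. We call $\chi$ \emph{indecomposable} if there is no nonempty proper subset $S$ of the support such that $\chi_S$ extends over $W$.

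\begin{theorem}\label{thm:flat}
Let $W$ be a topological $4$-manifold with $b_1(W)=b_2(W)=0$ whose boundary is a disjoint union of lens spaces $L_i$. If $\chi$ is indecomposable and its support has $w$ elements, then
$$\Bigl|\sum_i\sigma(L_i,\chi_i)\Bigr|\le 2-w.$$
In particular $w\le2$.
\end{theorem}

There is no condition on the order of $\chi$, on $\pi_1(W)$, or on the torsion of $H_1(W)$. Casson and Gordon \cite{CG} obtained such bounds for ribbon knots, and for slice knots when the character has prime power order. Fintushel and Stern \cite{FS87}, Mati\'c \cite{Ma} and Ruberman \cite{Ru} treated characters of other orders on smooth manifolds, by counting reducible flat connections. We follow their strategy. The new step is to smooth $W$ by a connected sum with a simply connected manifold, and then to remove the obstruction space that this summand creates. This is possible because curvature is an isotropic vector, a mechanism that also underlies the virtual classes of Borisov and Joyce \cite{BJ}.

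\begin{theorem}\label{thm:CG}
If $|\sigma(L(m^2,q),\chi)|\le1$ for every character $\chi$ of order dividing $m$, then $L(m^2,q)$ bounds a smooth $\Q$-homology ball.
\end{theorem}

Together with Lisca's list \cite{Li1}, this proves a conjecture that is implicit in \cite{CG}. Eisermann and Lamm \cite{EL} formulated it as a lattice point problem and verified it for odd $m<5000$. We express $\sigma$ as a lattice minimum and extend the theta function argument of Elkies \cite{El} to non-characteristic vectors. Greene \cite{Gr} earlier used Elkies's theorem to compare correction terms with Lisca's lattice obstruction.

We turn to consequences. It has been conjectured that a rational homology sphere whose linking form is zero in the Witt group $W(\Q/\Z)$ bounds a topological $\Q$-homology ball (see \cite{KL} and \cite[Section 1]{ACP}). This is false.

\begin{corollary}\label{cor:inj}
The map $\lens\to\ttop$ is injective. In particular, the kernel of $\ttop\to W(\Q/\Z)$ contains a subgroup isomorphic to $\Z^\infty$.
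\end{corollary}

The next corollary settles the conjecture that the two notions of sliceness agree for $2$-bridge knots \cite[Conjecture 1]{FM}; see \cite{Mi} for earlier progress. It also extends \cite[Corollary 1.7]{ACP} to topological concordance.

\begin{corollary}\label{cor:knots}
A connected sum of $2$-bridge knots is topologically slice if and only if it is smoothly slice. Every such sum is concordant to a connected sum $K$ of $2$-bridge knots such that $\det K$ divides $\det J$ for all $J$ topologically concordant to $K$.
\end{corollary}

The following was known for prime power orders \cite{GL} and for smooth cobordisms (see \cite{FS87,Ma,Ru,Li2}).

\begin{corollary}\label{cor:Z}
Lens spaces that are topologically $\Z$-homology cobordant are orientation preserving diffeomorphic.
\end{corollary}

Kim and Livingston \cite{KL} showed that, for distinct primes $a$ and $b$, the lens space $L(ab,1)$ does not split smoothly in the sense below. They conjectured that it does split topologically.

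\begin{corollary}\label{cor:split}
If $a,b>1$ and $ab\ne4$, then $L(ab,1)$ is not topologically $\Q$-homology cobordant to any $Y_a\#Y_b$ with $|H_1(Y_a)|=a$ and $|H_1(Y_b)|=b$.
\end{corollary}

Question 1.11 of \cite{ACP} asks whether every class in $\Theta^3_\Q$ has a representative whose first homology embeds in that of all the others. Theorem~\ref{thm:main} answers the topological version for the classes of sums of lens spaces. We do not settle the question for arbitrary classes in either category.

\subsection*{Organization of the paper}
Section~\ref{sec:lens} reduces Theorem~\ref{thm:main} to a structural statement, Theorem~\ref{thm:pairs}. Section~\ref{sec:lattices} proves Theorem~\ref{thm:CG}, and Section~\ref{sec:flat}, which is independent of it, proves Theorem~\ref{thm:flat}. The two are combined in Section~\ref{sec:proof}. The corollaries are proved in Section~\ref{sec:cons}.

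\subsection*{Notation and conventions}
All $4$-manifolds are compact, connected and oriented, and they are topological unless we call them smooth. Homology has integer coefficients unless stated otherwise. A lens space $L(n,q)$ has $0<q<n$, and $\bar q\in(0,n)$ is the inverse of $q$ modulo $n$. We regard $S^3$ as the empty connected sum.

\section{The lens space subgroup}\label{sec:lens}

Write $n/q=a_1-1/(a_2-\dots-1/a_k)$ with all $a_i\ge2$. Let $P(n,q)$ be the positive definite lattice with basis $v_1,\dots,v_k$, where $v_i^2=a_i$, $v_i\cdot v_{i+1}=-1$, and the other products vanish. We use Lisca's theorem in the form in which he proves it.

\begin{theorem}[{\cite[proof of Theorem 1.2]{Li1}}]\label{thm:Lisca}
If each of $P(n,q)$ and $P(n,n-q)$ embeds in the standard lattice of its own rank, then $L(n,q)$ bounds a smooth $\Q$-homology ball.
\end{theorem}

For $\nu\ge2$, let $F_\nu$ be the set of fractions $m^2\nu/(m\nu l+1)$ with $m>l>0$ coprime \cite{Li2}. Following \cite[Definition 2.2]{ACP}, call $L(n,q)$ \emph{reduced} if it bounds no smooth $\Q$-homology ball and neither $n/q$ nor $n/(n-q)$ lies in any $F_\nu$. A connected sum is \emph{reduced} if its summands are reduced and no two of them are orientation reversing diffeomorphic.

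\begin{proposition}[{\cite[Proposition 2.4]{ACP}}]\label{prop:red}
Each class in $\lens$ contains a unique reduced connected sum of lens spaces. Any other connected sum of lens spaces in the class has strictly larger first homology.
\end{proposition}

We will use a standard consequence of duality \cite{CG}. Suppose that $b_1(W)=b_2(W)=0$ and that $\partial W$ consists of rational homology spheres. Then the kernel $M$ of $H_1(\partial W)\to H_1(W)$ satisfies $M=M^\perp$ for the linking form. Hence, when the linking form is used to identify $H_1(\partial W)$ with its character group, $M$ is the group of characters that extend over $W$.

\begin{theorem}\label{thm:pairs}
Suppose that $b_1(W)=b_2(W)=0$ and that $\partial W$ is a disjoint union of reduced lens spaces. Then the boundary components can be partitioned into pairs $\{L_i,L_j\}$ with $L_j\cong-L_i$, so that $M$ is the direct sum of the graphs of isomorphisms $H_1(L_i)\to H_1(L_j)$.
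\end{theorem}

We prove this in Section~\ref{sec:proof}, and now deduce the main theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be the reduced representative, and let $W_0$ be a topological $\Q$-homology cobordism from $L$ to $Y$. We claim that $H_1(L)\to H_1(W_0)$ is injective; we may assume $L\ne S^3$. As in \cite{ACP}, form the double $W_0\cup_Y-W_0$. Attach $3$-handles along the spheres that separate the summands at its two ends. Theorem~\ref{thm:pairs} applies to the result. Since $L$ is reduced, each pair has one member at each end. So $M$ contains no nonzero element supported at one end, and the claim follows.

Let $M_0\subset H_1(-L)\oplus H_1(Y)$ be the kernel for $W_0$, and put $B=M_0\cap H_1(Y)$. We have $M_0=M_0^\perp$ and $M_0\cap H_1(-L)=0$. So $M_0$ projects onto $H_1(-L)$ and onto $B^\perp$, and it is the graph of a surjection $B^\perp\to H_1(L)$ that has kernel $B$ and preserves linking forms. Thus $B^\perp/B\cong H_1(L)$. A subquotient of a finite abelian group is isomorphic to a subgroup, so $H_1(L)$ embeds in $H_1(Y)$.

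Taking $Y=S^3$ shows that $\lens\to\ttop$ is injective. Uniqueness then follows from Proposition~\ref{prop:red}.

Conversely, let $G$ and $B$ be as in the statement. The form on $G$ is presented by an integral lattice $\Lambda_0$ \cite{Wa}, and $B$ determines an overlattice $\Lambda_1$ that presents $B^\perp/B$. Lattices presenting the same form become isometric after adding unimodular summands \cite{Du}. So, after adding the same summand to $\Lambda_0$ and $\Lambda_1$, we may assume that $\Lambda_1$ is the intersection lattice of a $2$-handlebody $X_1$ with boundary $L$. Represent a basis of $\Lambda_0$ by band sums of parallel copies of the attaching circles. The trace $X_0$ of this framed link embeds in the interior of $X_1$ and induces the inclusion $\Lambda_0\subset\Lambda_1$. Its complement is a smooth $\Q$-homology cobordism from $\partial X_0$ to $L$, and $\partial X_0$ has the required linking form.
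\end{proof}

\section{Signatures and lattices}\label{sec:lattices}

Put $\gamma(\zeta)=(\zeta+1)/(\zeta-1)$. For a suitable identification of the characters of $L(n,q)$ with $\Z/n$, the Casson--Gordon signature is
\begin{equation}\label{eq:cot}
\sigma(j)=\frac1n\sum_{\zeta^n=1,\ \zeta\ne1}\gamma(\zeta)\gamma(\zeta^{\bar q})(\zeta^{-j}-1),
\end{equation}
up to an overall sign convention that plays no role here \cite[Proposition 2.12]{APS}. It changes sign with the orientation.

Let $\saw{x}=x-\lfloor x\rfloor-\frac12$ for $x\notin\Z$, and $\saw{x}=0$ for $x\in\Z$. This function satisfies the distribution relation $\sum_{t\bmod m}\saw{x+\frac tm}=\saw{mx}$. Let $s(q,n)=\sum_{i\bmod n}\saw{\frac in}\saw{\frac{iq}n}$ be the Dedekind sum, and set
$$S_n(j)=\sum_{i\bmod n}\saw{\tfrac{j-i}n}\saw{\tfrac{iq}n},\qquad
S'_n(j)=\sum_{i\bmod n}\saw{\tfrac{j-i+1/2}n}\saw{\tfrac{iq+1/2}n}.$$
Since $\sum_{l\bmod n}\saw{\frac ln}\zeta^l=\gamma(\zeta)/2$, Fourier inversion gives
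\begin{equation}\label{eq:S}
\sigma(j)=4s(q,n)+4S_n(j).
\end{equation}
Now $S_n(j)-S_n(j-1)=-\frac12\saw{\frac{jq}n}-\frac12\saw{\frac{(j-1)q}n}$. Therefore
\begin{align}
\sigma(j)&=-4\sum_{i=1}^{j-1}\saw{\tfrac{iq}n}-2\saw{\tfrac{jq}n}&&(0<j<n),\label{eq:saw}\\
\sigma(j)&\equiv-\tfrac{2qj^2}n+2j-1+2\lfloor\tfrac{jq}n\rfloor+2\lfloor\tfrac jn\rfloor\pmod{4\Z}&&(n\nmid j).\label{eq:mod4}
\end{align}

The first lemma is classical \cite[Section 7]{AB68}. We include a short proof.

\begin{lemma}\label{lem:AB}
If an isomorphism between the character groups of two lens spaces preserves $\sigma$, then the lens spaces are orientation preserving diffeomorphic.
\end{lemma}

\begin{proof}
Let the spaces be $L(n,q)$ and $L(n,q_2)$; we may assume $n\ge3$. By \eqref{eq:cot} and Fourier inversion, there are units $a,b,c,d$ modulo $n$, with $a\equiv qb$ and $c\equiv q_2d$, such that $\gamma(\zeta^a)\gamma(\zeta^b)=\gamma(\zeta^c)\gamma(\zeta^d)$ for all $n$th roots of unity $\zeta\ne1$. Clearing denominators gives
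$$(\zeta^a+\zeta^b)(1+\zeta^{c+d})=(\zeta^c+\zeta^d)(1+\zeta^{a+b}),$$
and this also holds for $\zeta=1$. So the exponents on the two sides agree as multisets in $\Z/n$. Locating $a$ on the right, we find that $a=c$, $a=d$, $b=-c$ or $b=-d$. Take $\zeta$ primitive and cancel the corresponding factor $\gamma$. This gives $\{a,b\}=\pm\{c,d\}$, so $q_2\equiv q^{\pm1}$.
\end{proof}

\begin{lemma}\label{lem:F}
Let $n=m^2\nu$ with $m,\nu\ge2$. Suppose that $|\sigma(m\nu)|\le1$ and that $\sigma(mt)=\sigma(mt-m\nu)$ whenever $\nu\nmid t$. Then $L(n,q)$ is not reduced.
\end{lemma}

\begin{proof}
Let $\Omega\subset\Z/m\nu$ be the set of residues not divisible by $\nu$. For $0<c<m$ let $I_c=\{t\in\Omega:0<t<c\nu\}$, which has $c(\nu-1)$ elements. Take $c\equiv q\pmod m$. For $t\in\Omega$, formula \eqref{eq:mod4} gives
$$0=\tfrac12\bigl(\sigma(mt)-\sigma(mt-m\nu)\bigr)\equiv\nu(q+m)+\lfloor q/m\rfloor+\mathbf 1_{I_1}(t)+\mathbf 1_{I_c}(qt)\pmod2.$$
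So $qI_1$ is either $I_c$ or $\Omega\setminus I_c=-I_{m-c}$. Counting elements shows that $qI_1=\pm I_1$. After reversing orientation if necessary, $qI_1=I_1$, and so $q\equiv u\pmod{m\nu}$ with $1\le u<\nu$. If $u\ge2$, the least $t>0$ with $tu\ge\nu$ lies in $I_1$ and has $\nu\le tu<2\nu$, a contradiction. Hence $q=m\nu l+1$ with $0\le l<m$.

If $l=0$, then \eqref{eq:saw} gives $\sigma(m\nu)=2\nu(m-1)-1\ge3$, which is excluded. So $l>0$, and $n/q\in F_{\nu g^2}$ with $g=\gcd(m,l)$.
\end{proof}

Now let $P=P(n,q)$, with dual basis $v_1^*,\dots,v_k^*$. The vector $v_1^*$ generates the dual lattice modulo $P$, and
$$(v_1^*)^2=q/n,\qquad v_1^*\cdot v_k^*=1/n,\qquad (v_k^*)^2=\bar q/n.$$
Put $E=\sum v_i$ and $K=v_1^*+v_k^*-E$. Then $K\cdot v_i=2-a_i$, so $K$ is characteristic for $P$. We have $E^2=\sum(a_i-3)+k+2$, and we will use the classical formula \cite{HZ}
\begin{equation}\label{eq:HZ}
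12s(q,n)=\frac{q+\bar q}n+\sum_i(a_i-3).
\end{equation}
Define
$$g(j)=\min\{z^2:z\in2jv_1^*-E+2P\},\qquad 4D(j)+k=\min\{z^2:z\in2jv_1^*+K+2P\}.$$
Up to sign, the numbers $D(j)$ are the correction terms of $L(n,q)$, and their expression below is a form of the one in \cite{JRW}. We will not need Floer homology.

\begin{lemma}\label{lem:min}
We have $g(0)=E^2$, and $g(j)=E^2-2-2\sigma(j)$ for $0<j<n$. For all $j$,
$$D(j)=s(q,n)-2S'_n(j).$$
\end{lemma}

\begin{proof}
Write vectors as $y=\sum y_iv_i$, and set $y_0=y_{k+1}=0$. Then
\begin{equation}\label{eq:form}
y\cdot y'=\sum_{i=0}^k(y_{i+1}-y_i)(y'_{i+1}-y'_i)+\sum_{i=1}^k(a_i-2)y_iy'_i.
\end{equation}
For an interval $I\subset\{1,\dots,k\}$, put $v_I=\sum_{i\in I}v_i$ and $\alpha_I=\sum_{i\in I}(a_i-2)$, so that $v_I^2=\alpha_I+2$. Given $y\in P$, split the sets $\{i:y_i\ge t\}$ and $\{i:y_i\le-t\}$, for integers $t\ge1$, into maximal intervals. This writes $y$ as a sum of vectors $\pm v_I$, whose pairwise products are nonnegative by \eqref{eq:form}. It follows that $z$ is shortest in $z+2P$ provided $|z\cdot v_I|\le\alpha_I+2$ for all $I$.

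Let $r\in jv_1^*+P$ have all its coordinates in $[0,1)$. Then $r_1$ and $r_k$ are the fractional parts of $jq/n$ and $j/n$. For $I=[s,t]$, the integer $r\cdot v_I$ equals
$$\sum_{i\in I}(a_i-2)r_i+(r_s-r_{s-1})+(r_t-r_{t+1}).$$
So $-1\le r\cdot v_I\le\alpha_I+1$, and $r\cdot v_I\ge0$ if $I$ contains $1$ or $k$. Since $K\cdot v_I=-\alpha_I$, each of the vectors
$$2r+K,\qquad 2r+K-2v_1^*,\qquad 2r+K-v_1^*-v_k^*=2r-E$$
is shortest in its coset of $2P$. In particular $g(0)=E^2$. Comparing the first two vectors gives
\begin{equation}\label{eq:diff}
D(j)-D(j-1)=2r_1-1+\tfrac1n=2\saw{\tfrac{jq+1/2}n}.
\end{equation}
The third gives $g(j)-E^2=4\bigl(D(j)-D(0)-r_1-r_k\bigr)$. For $0<j<n$ this equals $-2-2\sigma(j)$, by \eqref{eq:diff} and \eqref{eq:saw}.

The function $-2S'_n$ also satisfies \eqref{eq:diff}, so it remains to compare values at $0$. We have $K^2=E^2-4+(q+\bar q+2)/n$. By \eqref{eq:HZ}, $D(0)=3s(q,n)-\frac{n-1}{2n}$. Expanding the definition gives $S'_n(0)=-s(q,n)+\frac{n-1}{4n}$, as required.
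\end{proof}

The next lemma extends the theorem of Elkies \cite{El}. The constant $3$ is optimal, as a vector of norm $4$ in $E_8$ shows.

\begin{lemma}\label{lem:theta}
Let $\Lambda$ be a positive definite unimodular lattice of rank $k$, and let $y\in\Lambda$. If every vector in $y+2\Lambda$ has norm at least $k-3$, then $\Lambda\cong\Z^k$.
\end{lemma}

\begin{proof}
Let $a$ be the minimal norm in $y+2\Lambda$, and write $Q=e^{\pi i\tau}$. The Jacobi functions $\theta_2=\sum_l Q^{(l+1/2)^2}$, $\theta_3=\sum_l Q^{l^2}$ and $\theta_4=\sum_l(-1)^lQ^{l^2}$ have no zeros in the upper half plane. Put
$$\Theta(\tau)=\sum_{z\in y+2\Lambda}Q^{z^2/4},\qquad h=\frac{\Theta}{\theta_2^a\theta_3^{k-a}}.$$
All norms in $y+2\Lambda$ are congruent to $a$ modulo $4$. So $h$ is invariant under $\tau\mapsto\tau+2$, and it is bounded at the cusp $\infty$. By Poisson summation,
\begin{equation}\label{eq:Poisson}
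h(-1/\tau)=\frac{\sum_{x\in\Lambda}(-1)^{x\cdot y}Q^{x^2}}{\theta_4^a\theta_3^{k-a}}.
\end{equation}
This is also invariant under $\tau\mapsto\tau+2$, and it tends to $1$ at $\infty$. Thus $h$ is invariant under $\Gamma(2)$ and is regular at the cusps $\infty$ and $0$.

Consider the remaining cusp $1$. Let $c\in\Lambda$ be characteristic. Then $\Theta(\tau+1)$ is a constant times $\sum_x(-1)^{x\cdot(y+c)}Q^{(x+y/2)^2}$. So Poisson summation shows that $\tau^{-k/2}\Theta(1-1/\tau)$ is bounded as $\operatorname{Im}\tau\to\infty$. Up to constants, $\tau^{-1/2}\theta_2(1-1/\tau)$ and $\tau^{-1/2}\theta_3(1-1/\tau)$ equal $\theta_4(\tau)$ and $\theta_2(\tau)$. Hence
$$h(1-1/\tau)=O\bigl(|Q|^{-(k-a)/4}\bigr).$$
The local parameter at this cusp is $Q$, and $k-a<4$, so there is no pole. Therefore $h$ is constant, equal to $1$.

The coefficient of $Q$ in \eqref{eq:Poisson} now gives $\sum_{x^2=1}(-1)^{x\cdot y}=2k-4a$. So $\Lambda$ has at least $4a-2k\ge2(k-6)$ unit vectors, and it splits as a standard lattice plus a unimodular lattice of rank at most $6$. Positive definite unimodular lattices of rank less than $8$ are standard.
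\end{proof}

When $n=m^2$, the lattice $\Lambda=P+\Z\,mv_1^*$ is integral, because $(mv_1^*)^2=q$. It contains $P$ with index $m$, so it is unimodular. The first identity in \eqref{eq:sums} below is due to Sikora; see \cite{EL}.

\begin{lemma}\label{lem:avg}
Let $n=m^2$, and suppose that $|\sigma(mt)|\le1$ for all $t$. The integers $j$ for which $K+2jv_1^*$ is a characteristic vector of $\Lambda$ form one residue class $j_0$ modulo $m$, and
$$\sum_{t\bmod m}D(j_0+mt)=0.$$
\end{lemma}

\begin{proof}
Put $q'=q+m(m+q)$, which is coprime to $2m$. We have
$$(K+2jv_1^*)\cdot mv_1^*=-m+(q+1+2jq)/m.$$
The vector is characteristic exactly when this is an integer congruent to $q$ modulo $2$, that is, when $jq\equiv-(1+q')/2\pmod m$. This defines $j_0$.

By \eqref{eq:mod4} and the hypothesis, $\sigma(mt)=-(-1)^{\lfloor tq'/m\rfloor}$ for $0<t<m$. The function $\epsilon(x)=2\saw{2x}-4\saw{x}$ equals $(-1)^{\lfloor2x\rfloor}$ when $2x\notin\Z$, and it vanishes otherwise. Expanding and using the distribution relation, we get
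\begin{equation}\label{eq:signs}
-\sum_{t\bmod m}\sigma(mt)=\frac12\sum_{t\bmod2m}\epsilon\bigl(\tfrac t{2m}\bigr)\epsilon\bigl(\tfrac{tq'}{2m}\bigr)=8s(q',2m)-4s(q,m).
\end{equation}
The distribution relation, applied to \eqref{eq:S} and to Lemma~\ref{lem:min}, also gives
\begin{equation}\label{eq:sums}
\sum_{t\bmod m}\sigma(mt)=4ms(q,n)-4s(q,m),\qquad \sum_{t\bmod m}D(j_0+mt)=ms(q,n)-2S'_m(j_0).
\end{equation}
Substituting $l=j_0-i$ in the definition of $S'_m$ yields
$$S'_m(j_0)=-\sum_{l\bmod m}\saw{\tfrac{2l+1}{2m}}\saw{\tfrac{q'(2l+1)}{2m}}=s(q,m)-s(q',2m).$$
Therefore $4\sum_t D(j_0+mt)=\sum_t\sigma(mt)+8s(q',2m)-4s(q,m)$, which is zero by \eqref{eq:signs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CG}]
Let $n=m^2$, and mark the objects associated with $L(n,n-q)$ by a check. Since $s(n-q,n)=-s(q,n)$, formula \eqref{eq:HZ} gives $\sum(a_i-3)+\sum(\check a_i-3)=-2$. The hypothesis does not depend on the orientation, so we may assume that $\sum(a_i-3)\ge-1$. Then $E^2\ge k+1$.

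The coset $E+2\Lambda$ is the union of the cosets $2mtv_1^*-E+2P$. By Lemma~\ref{lem:min}, its vectors have norm at least $E^2-4\ge k-3$. So $\Lambda\cong\Z^k$ by Lemma~\ref{lem:theta}. Characteristic vectors of $\Z^k$ have norm at least $k$, so $D(j_0+mt)\ge0$ for all $t$. By Lemma~\ref{lem:avg}, all these numbers vanish.

The formula in Lemma~\ref{lem:min} shows that $\check D(j)=-D(j-\bar q)$. So $\check D$ vanishes on a residue class modulo $m$. The corresponding cosets of $2\check P$ make up a coset $y+2\check\Lambda$ of minimal norm $\check k$. Each of these cosets of $2\check P$ is characteristic for $\check P$, so all norms in $y+2\check\Lambda$ are congruent to $\check k$ modulo $8$. From $(y+2x)^2-y^2=4(y\cdot x+x^2)$ we see that $y\cdot x\in\Z$ for all $x\in\check\Lambda$, and hence $y\in\check\Lambda$. Lemma~\ref{lem:theta} gives $\check\Lambda\cong\Z^{\check k}$. Theorem~\ref{thm:Lisca} completes the proof.
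\end{proof}

\section{Flat connections}\label{sec:flat}

In this section we prove Theorem~\ref{thm:flat}. Let $\partial W=L_1\sqcup\dots\sqcup L_p$, numbered so that $\chi_1\ne1$. Put $\Sigma=\sum\sigma(L_i,\chi_i)$, and suppose for a contradiction that $|\Sigma|>2-w$.

There is a closed simply connected $4$-manifold $V$ such that $W\#V$ is smoothable: one kills the Kirby--Siebenmann invariant with the $E_8$-manifold and then adds copies of $S^2\times S^2$ \cite[Section 8.6]{FQ}. Cone off the boundary of $W\#V$ to obtain a smooth orbifold $X$ with cone points $x_1,\dots,x_p$, and fix an orbifold metric. Then $b_1(X)=0$ and $b^+(X)=b^+(V)=:b$.

A character $\psi$ of $W$ that extends $\chi$ defines a flat orbifold line bundle $\C_\psi$ on $X$. Let $h^1$ and $h^\pm$ be the complex dimensions of $H^1(X;\C_\psi)$ and $H^\pm(X;\C_\psi)$. The Euler characteristic of $W$ is $2-p$, and each of the $p-w$ cones on which $\psi$ is trivial contributes $1$ to the twisted Euler characteristic of $X$. Together with the signature theorem \cite[Theorem 2.4]{APS}, this gives
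$$h^++h^--2h^1=2-w+b_2(V),\qquad h^+-h^-=\operatorname{sign}(V)\pm\Sigma.$$
Hence the integer
\begin{equation}\label{eq:kappa}
\kappa=h^1-h^++b=\tfrac12(w-2\mp\Sigma)
\end{equation}
does not depend on $\psi$. Reversing the orientation if necessary, we may assume that $\kappa>0$.

\subsection*{The moduli space}
We use gauge theory on orbifolds as in \cite{FS85}. Fix an extension $\psi_0$ of $\chi$, and let $A_0$ be the flat connection on $\mathcal V=\C_{\psi_0}\oplus\C$. Let $\mathcal A$ be the space of $L^2_5$ unitary connections on $\mathcal V$ with the same determinant as $A_0$. Let $\mathcal G$ be the group of $L^2_6$ gauge transformations of determinant one, and let $\ad$ be the associated $\mathfrak{su}(2)$-bundle.

Since $\chi_1\ne1$, evaluation at $x_1$ maps $\mathcal G$ onto the diagonal circle $T\subset SU(2)$. The kernel acts freely on $\mathcal A$, and the quotient $\mathcal B$ is a Hilbert manifold with a $T$-action. The self-dual curvature $F^+$ is an equivariant section of a Hilbert bundle $\mathcal E\to\mathcal B$. For $\ad$-valued $2$-forms, let $\langle\alpha,\beta\rangle$ be the integral of $\alpha\wedge\beta$ contracted with the inner product of $\ad$. Thus $\langle\alpha,\alpha\rangle=\|\alpha^+\|^2-\|\alpha^-\|^2$. As $A_0$ is flat, Chern--Weil theory gives
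\begin{equation}\label{eq:CW}
\langle F_A,F_A\rangle=0\qquad\text{for all }A\in\mathcal A.
\end{equation}
So the zero set $R\subset\mathcal B$ of $F^+$ consists of the flat connections, and it is compact.

A fixed point $[A]\in R^T$ is a sum of flat line bundles $\C_{\psi_1}\oplus\C_{\psi_2}$, which we order so that $\psi_1|_{L_1}=\chi_1$. On each $L_i$ the two characters are $\chi_i$ and $1$, in some order. So $\psi_1|_{\partial W}=\chi_S$ for a nonempty subset $S$ of the support. By indecomposability, $\psi_1|_{\partial W}=\chi$ and $\psi_2|_{\partial W}=1$. Therefore
\begin{equation}\label{eq:split}
\ad=\R\oplus\C_\psi,\qquad\text{where }\psi=\psi_1\psi_2^{-1}\text{ extends }\chi,
\end{equation}
and $T$ acts on $\C_\psi$ with weight $2$. The set $R^T$ contains $[A_0]$, and it is finite because $H_1(W)$ is finite.

Let $\mathcal D_A=d_A^*\oplus d_A^+$ act on $\ad$-valued $1$-forms. If $A$ preserves an ordered splitting $\ell_1\oplus\ell_2$, then $\mathcal D_A$ is the sum of the untwisted operator and a complex linear operator. Once we fix an orientation for the determinant line of the untwisted operator, this gives an orientation $o(A)$ of $\det\mathcal D_A$. On a closed smooth $4$-manifold, Donaldson \cite[Section 3, especially Proposition 3.25]{Do} proved the following.
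\begin{enumerate}
\item Gauge transformations of determinant one preserve the orientations of $\det\mathcal D$ over the space of connections.
\item The orientations defined by two splittings $\ell_1\oplus\ell_2$ and $\ell_1'\oplus\ell_2'$ differ by $(-1)^{(c_1(\ell_1)-c_1(\ell_1'))^2}$.
\end{enumerate}

\begin{lemma}\label{lem:or}
The line bundle $\det\mathcal D$ over $\mathcal B$ has an orientation that equals $o(A)$ at every $[A]\in R^T$.
\end{lemma}

\begin{proof}
Let $C$ be a union of small cones about the points $x_i$. Let $\mathcal A'$ consist of the connections equal to $A_0$ over $C$, and $\mathcal G'$ of the gauge transformations equal to the identity over $C$. The gauge group of each cone retracts onto the centralizer of $\chi_i\oplus1$ in $SU(2)$, which is connected. So every component of $\mathcal G$ meets $\mathcal G'$. For the same reason, every point of $R^T$ has a representative in $\mathcal A'$ whose ordered splitting agrees over $C$ with that of $A_0$.

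Replace the cones by simply connected plumbings with the same boundaries, to obtain a closed smooth manifold $\widehat X$. Each $\C_{\chi_i}$ extends over its plumbing as a line bundle with connection. Fixing these extensions turns each $A\in\mathcal A'$ into a connection $\widehat A$ on a $U(2)$-bundle over $\widehat X$. The connections $A$ and $A_0$ agree on the region that was changed. So the excision principle (\cite[Section 3]{Do}, \cite[Section 7.1]{DK}) identifies the orientations of $\det\mathcal D_A\otimes\det\mathcal D_{A_0}$ with those of $\det\mathcal D_{\widehat A}\otimes\det\mathcal D_{\widehat A_0}$. This identification is continuous in $A$, is $\mathcal G'$-equivariant, and respects direct sums and complex orientations.

Orientability now follows from (1). For $[A]\in R^T$, the first summands of $\widehat A$ and $\widehat A_0$ differ by a flat line bundle. Its Chern class is torsion, so the sign in (2) is $+1$.
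\end{proof}

\subsection*{Removing the obstruction space of $V$}
We first reduce to finite dimensions. Choose finitely many smooth sections of $\mathcal E$ that span $\coker d_A^+$ at every point of $R$, and replace them by finitely many of their Fourier components under $T$. This gives a finite-dimensional real representation $N$ of $T$ and a smooth equivariant bundle map $\lambda\colon\mathcal B\times N\to\mathcal E$ such that $d_A^+\oplus\lambda_A$ is onto along $R$. A small invariant neighbourhood $Z$ of $R=R\times\{0\}$ in
$$\{([A],v)\in\mathcal B\times N:F_A^+=\lambda_A(v)\}$$
is then a finite-dimensional smooth $T$-manifold. The zero set of the map $v\colon Z\to N$ is $R$.

Let $U\subset X$ be the complement of a closed ball in $V$. It is an open, simply connected subset of the smooth part of $X$. Choose closed real $2$-forms $\omega_1,\dots,\omega_b$ with compact support in $U$ and with $\int\omega_i\wedge\omega_j=\delta_{ij}$. Fix a point of $U$. The fibre of $\ad$ there defines an oriented equivariant rank three bundle $\mathfrak g$ over $\mathcal B$. If $A$ is flat and $\xi=(\xi_1,\dots,\xi_b)\in\mathfrak g^b$, extend each $\xi_j$ to an $A$-parallel section over $U$, and put
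$$\omega_A(\xi)=\sum_j\omega_j\otimes\xi_j.$$
This form is $d_A$-closed, and $\langle\omega_A(\xi),\omega_A(\xi)\rangle=|\xi|^2$. So for $\xi\ne0$ no form $\omega_A(\xi)-d_Aa$ is anti-self-dual. In other words, $\xi\mapsto\omega_A(\xi)^+$ injects $\mathfrak g^b$ into $\coker d_A^+$.

A continuous equivariant right inverse of $d_A^+\oplus\lambda_A$ provides injective linear maps $\iota_A\colon\mathfrak g^b\to N$, for $[A]\in R$, with
$$\lambda_A\iota_A(\xi)\equiv\omega_A(\xi)^+\pmod{\im d_A^+}.$$
After shrinking $Z$, extend $\iota$ to a continuous equivariant injective bundle map over $Z$. Let $\mathcal O=N/\im\iota$, and let $\bar v$ be the section of $\mathcal O$ induced by $v$. The next lemma is the key point.

\begin{lemma}\label{lem:key}
If $Z$ is small enough, the zero set of $\bar v$ is $R$.
\end{lemma}

\begin{proof}
Otherwise there are points $([A_n],v_n)\in Z$ converging to some $([A],0)$, with $v_n=\iota(\xi_n)$ and $\xi_n\ne0$. We may assume that $A$ is smooth and that $A_n\to A$ in $L^2_5$. We may also assume that $\varepsilon_n=|\xi_n|\to0$ and that $\xi_n/\varepsilon_n$ converges to a unit vector $\xi$.

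Put $\phi_n=F_{A_n}/\varepsilon_n$. Then $\phi_n^+\to\lambda_A\iota_A(\xi)$ in $L^2_4$, and \eqref{eq:CW} bounds $\phi_n^-$ in $L^2$. The Bianchi identity reads $d_{A_n}\phi_n^-=-d_{A_n}\phi_n^+$, and $d_A$ has injective symbol on anti-self-dual forms. So $\phi_n^-$ is bounded in $L^2_4$. A subsequence of $\phi_n$ therefore converges in $C^1$ to a form $\phi$ with
$$d_A\phi=0,\qquad\langle\phi,\phi\rangle=0,\qquad\phi^+=\omega_A(\xi)^++d_A^+a$$
for some $1$-form $a$.

We claim that $\langle\phi,\omega_A(\xi)\rangle=0$. Trivialize $\ad$ over $U$ using $A$, so that $\phi|_U$ is a closed $\mathfrak{su}(2)$-valued form. Let $f\colon S^2\to U$ be smooth. The connections $f^*A_n$ converge in $C^1$ to the product connection. By the slice theorem on $S^2$, gauge transformations converging uniformly to the identity put them in the form $d+a_n$, with $d^*a_n=0$ and $a_n\to0$ in $L^2_1$. Since $H^1(S^2;\R)=0$,
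$$\|a_n\|_{L^2_1}\le C\|da_n\|_{L^2}\le C'\bigl(\varepsilon_n+\|a_n\|_{L^2_1}^2\bigr).$$
Hence $\|a_n\|_{L^2_1}=O(\varepsilon_n)$. By Stokes' theorem, the curvature $da_n+a_n\wedge a_n$ has integral $O(\varepsilon_n^2)$. Dividing by $\varepsilon_n$ and passing to the limit gives $\int_{S^2}f^*\phi=0$. As $U$ is simply connected, spheres generate $H_2(U)$. So $\phi|_U$ is exact, and the claim follows.

The form $\alpha=\phi-\omega_A(\xi)-d_Aa$ is anti-self-dual, so $\langle\alpha,\alpha\rangle\le0$. On the other hand, Stokes' theorem and the claim give
$$\langle\alpha,\alpha\rangle=\langle\phi,\phi\rangle-2\langle\phi,\omega_A(\xi)\rangle+|\xi|^2=1.$$
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
At $[A]\in R$ the section $\bar v$ is differentiable, because it is a continuous family of linear maps applied to a smooth map vanishing there. Regard $d_A^+$ as an operator on $T_{[A]}\mathcal B$. There is an exact sequence
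\begin{equation}\label{eq:seq}
0\to\ker d_A^+\to T_{[A]}Z\xrightarrow{\ d\bar v\ }\mathcal O_{[A]}\to(\coker d_A^+)/\mathfrak g^b\to0.
\end{equation}
The determinant line of this operator differs from $\det\mathcal D_A$ by the Lie algebra of $T$. The bundles $N$ and $\mathfrak g$ are orientable. So Lemma~\ref{lem:or} gives orientations of $\mathcal O$ and, after shrinking, of $Z$.

Let $[A]\in R^T$, and use the splitting \eqref{eq:split}. We have $H^1(X;\R)=0$, and the $\omega_j^+$ project to a basis of $H^+(X;\R)$. So the outer terms of \eqref{eq:seq} are
$$H^1(X;\C_\psi)\qquad\text{and}\qquad H^+(X;\C_\psi)/\C^b.$$
Both are complex representations of weight $2$, and their dimensions differ by $\kappa$. Hence $d\bar v$ is an isomorphism on $T$-invariant parts, and $\dim Z-\operatorname{rank}\mathcal O=2\kappa$. The real summand in \eqref{eq:split} contributes the same operator and the same basis $\omega_j^+$ at every fixed point. By Lemma~\ref{lem:or}, the chosen orientations therefore differ from the complex orientations of the outer terms by a sign $\epsilon$ that does not depend on $[A]$.

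By Lemma~\ref{lem:key}, $\bar v$ has compact zero set. It pulls back the equivariant Thom class of $\mathcal O$ to a compactly supported class $e$ on $Z$. Write $H^*(BT;\Q)=\Q[u]$. The integral $\int_Ze$ lies in $\Q[u]$ and has degree $-2\kappa<0$, so it is zero. But the localization formula \cite{AB84} expresses it as a sum over $R^T$, and each point contributes $\epsilon(2u)^{-\kappa}$. So
$$0=\int_Ze=\epsilon\,|R^T|\,(2u)^{-\kappa}.$$
This is impossible, because $R^T$ is nonempty.
\end{proof}

\section{Proof of Theorem~\ref{thm:pairs}}\label{sec:proof}

Write $H_i=H_1(L_i)$, identified with its character group, and put $N_i=M\cap H_i$. Since $M=M^\perp$, the projection of $M$ to $H_i$ is $N_i^\perp$. Let $m=|N_i|$. Then $|H_i|=m^2\nu$ for some $\nu\ge1$. Under any identification $H_i\cong\Z/m^2\nu$, the subgroups $N_i$ and $N_i^\perp$ are generated by $m\nu$ and $m$.

Each nonzero $a\in N_i$ is indecomposable with $w=1$. So $|\sigma(L_i,a)|\le1$ by Theorem~\ref{thm:flat}. If $\nu=1$, then Theorem~\ref{thm:CG} shows that $L_i$ bounds a smooth $\Q$-homology ball, which is excluded. Hence $\nu\ge2$.

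Let $x\in N_i^\perp\setminus N_i$. Among the elements of $M$ with $i$th coordinate $x$, choose one with minimal support. It is indecomposable, and its support is not $\{i\}$. By Theorem~\ref{thm:flat} it has the form $(x,y)\in H_i\oplus H_j$ for some $j\ne i$. For each $a\in N_i$, the element $(x+a,y)\in M$ is also indecomposable, because $x+a\notin N_i$. Theorem~\ref{thm:flat} with $w=2$ gives
\begin{equation}\label{eq:match}
\sigma(L_i,x+a)=-\sigma(L_j,y)\qquad\text{for all }a\in N_i.
\end{equation}
If $m\ge2$, the hypotheses of Lemma~\ref{lem:F} now hold, and $L_i$ is not reduced. We conclude that $N_i=0$ for every $i$.

Take $x$ to be a generator of $H_i$, and let $(x,y)\in M\cap(H_i\oplus H_j)$ be as above. Since $N_i=N_j=0$, the elements $x$ and $y$ have the same order. Similarly, a generator $y'$ of $H_j$ lies in an element $(y',z)\in M\cap(H_j\oplus H_l)$. This element is orthogonal to $(x,y)$, while $y$ and $y'$ link nontrivially. So $l=i$. It follows that $|H_i|=|H_j|$, and that $(x,y)$ generates the graph of an isomorphism $H_i\to H_j$. The same orthogonality argument shows that $j$ is determined by $i$, so the boundary components fall into pairs.

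The sum of these graphs lies in $M$ and has order $|H_1(\partial W)|^{1/2}$, so it equals $M$. Every nonzero element of a graph is indecomposable with $w=2$. Theorem~\ref{thm:flat} and Lemma~\ref{lem:AB} then give $L_j\cong-L_i$. \qed

\section{Consequences of Theorem~\ref{thm:main}}\label{sec:cons}

\begin{proof}[Proof of Corollary~\ref{cor:inj}]
Injectivity was shown in the proof of Theorem~\ref{thm:main}. The group $\lens$ is isomorphic to $\Z^\infty\oplus(\Z/2)^\infty$ \cite[Proposition 2.5]{ACP}, and $W(\Q/\Z)$ has exponent $4$. So $4\lens\cong\Z^\infty$ embeds in the kernel.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
The branched double cover of a locally flat concordance is a topological $\Q$-homology cobordism. So if a sum of $2$-bridge knots is topologically slice, then its double cover is zero in $\lens$, by Corollary~\ref{cor:inj}. By \cite[Proposition 2.7]{ACP}, which rests on \cite{Li2}, the knot is smoothly slice.

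For the second statement, take the representative $K$ of \cite[Corollary 1.7]{ACP}, whose double cover is reduced. The determinant is the order of the first homology of the double cover, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Z}]
For a $\Z$-homology cobordism between two lens spaces, $M$ is the graph of an isomorphism. Its nonzero elements are indecomposable with $w=2$. Apply Theorem~\ref{thm:flat} and Lemma~\ref{lem:AB}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:split}]
The lens space $L=L(ab,1)$ is reduced \cite[Proposition 2.3]{ACP}. Suppose that there is a cobordism from $L$ to $Y_a\#Y_b$. The two ends have first homology of the same order, so $B=0$ in the proof of Theorem~\ref{thm:main}. The cobordism therefore induces an isomorphism $H_1(L)\cong H_1(Y_a)\oplus H_1(Y_b)$.

Use two copies of it to pass from $L\#L$ to $Y_a\#Y_b\#Y_a\#Y_b$. Exchange the two summands $Y_a$, and return to $L\#L$ along the same cobordisms. After attaching $3$-handles, we obtain a manifold with four reduced lens spaces as its boundary. Consider the first incoming copy of $L$. Its classes corresponding to $H_1(Y_b)$ are homologous to classes in the first outgoing copy. Its classes corresponding to $H_1(Y_a)$ are homologous to classes in the second outgoing copy. So this component has two partners, contradicting Theorem~\ref{thm:pairs}.
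\end{proof}

\end{document}
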